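\documentclass{amsart}
\usepackage{amssymb,mathrsfs,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\sD}{\mathscr D}
\newcommand{\sK}{\mathscr K}
\newcommand{\fm}{\mathfrak m}
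\newcommand{\z}{\mathbf z}
\newcommand{\bk}{\mathbf b}
\newcommand{\bH}{\mathbf H}
\newcommand{\D}{\mathbf D}
\newcommand{\B}{\mathbf B}
\newcommand{\tA}{\widetilde{\mathbf A}}
\newcommand{\sfM}{\mathsf M}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Kato}{\mathrm{Kato}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\scp}{\mathrm{sc}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\mom}{mom}
\DeclareMathOperator{\pr}{pr}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Completed cohomology and Kato's Euler system over the whole Hecke algebra}
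\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the class in local Iwasawa cohomology defined by the modular symbol $\{0-\infty\}$ is the localization of Kato's Euler system, for every prime $p$ and every cuspidal newform of weight at least two. No condition is imposed on the Galois representation at $p$ or on its reduction. The equality is the specialization of one integral identity over the whole Hecke algebra of completed cohomology, Eisenstein maximal ideals included. We also determine the denominators of the resulting universal Kato class: they are exactly those of the modular symbol.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $p$ be a prime, let $f$ be a cuspidal newform of weight $k\ge2$ and tame level $N$, and let $V_f$ be its cohomological $p$-adic Galois representation. Kato's Euler system \cite{K} gives a linear map
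$$\z_{\Kato}(f):V_f^*\longrightarrow H^1_{\Iw}(\Z[1/Np],V_f^*),$$
whose dual exponentials are the critical $L$-values of the twists of $f$.

A second map comes from the modular symbol $\{0-\infty\}$, regarded as in \cite{E} as a functional on the completed cohomology $\widetilde H^1_c$ of tame level $N$. Put
$$\Pi_0(V_f)=\widetilde\D(V_f(1))/\widetilde\D^+(V_f(1)).$$
This is a representation of the mirabolic group $P(\Q_p)$. By \cite[Corollaire II.2.9]{C2} it has finite codimension in the Banach representation $\Pi(V_f)$ of $\GL_2(\Q_p)$, and it equals $\Pi(V_f)$ when $V_f|_{G_{\Q_p}}$ is absolutely irreducible. A continuous linear form on $\Pi_0(V_f)$ fixed by $\mat p001$ is an element of $H^1_{\Iw}(\Q_p,V_f^*)$. In Section \ref{s:Phi} we construct, for every $f$, a $P(\Q_p)$-equivariant embedding
$$\Phi_f:V_f^*\otimes\Pi_0(V_f)\hookrightarrow\widetilde H^1_c .$$
It is normalized by $q$-expansions, with no reference to Euler systems or $L$-values. Restricting $\{0-\infty\}$ along $\Phi_f$ gives
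$$\z_M(f):V_f^*\longrightarrow H^1_{\Iw}(\Q_p,V_f^*).$$

\begin{theorem}\label{A}
For every prime $p$ and every cuspidal newform $f$ of weight $k\ge2$, we have $\z_M(f)=\loc_p\circ\,\z_{\Kato}(f)$.
\end{theorem}

Zhou \cite{Z} proved this when $V_f|_{G_{\Q_p}}$ is absolutely irreducible. Up to normalization, his classes $\z_M^\pm(f)$ are the values of $\z_M(f)$ on the eigenvectors of complex conjugation. Colmez and Wang \cite{CW} proved the equality under a hypothesis of local-global compatibility. This covers Zhou's case, and the case where the residual representation is absolutely irreducible and not scalar at $p$ (with a further condition if $p=2$). In the latter case they also interpolate the equality over the localized Hecke algebra.

Our main result is an integral identity which requires no localization. Let $\TT$ be the Hecke algebra of completed cohomology of tame level $N$. Let $E$ be the closed algebra of operators generated by $\TT$ and the Galois group, and let $\Gamma=\Gal(\Q(\zeta_{p^\infty})/\Q)$. A class $y\in H^1_{\Iw}(E)$ \emph{induces} a map $T\to H^1_{\Iw}(T)$ for every compact $E$-module $T$: we let $y(\gamma)$ be the image of $y$ under $e\mapsto e\gamma$. In particular this applies to every Galois stable lattice in every $V_f^*$ of tame level $N$.

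The modular symbol has denominators at Eisenstein primes. For $Q=\sum t_i\sigma_{a_i}\in\TT[\Gamma]$ put $Q^*=\sum t_i\mat{a_i}001^{-1}$. Let $\cI$ be the set of $Q$ such that
$$\{0-\infty\}\circ Q^*\circ\left(\mat1101-1\right)$$
is integral on the cohomology of each compact modular curve in the tower. For $Q\in\cI$, the modular symbol defines a class $\z_{M,Q}\in H^1_{\Iw}(\Q_p,E)$, which plays the role of $Q\cdot\z_M$ (Definition \ref{d:zM}).

\begin{theorem}\label{B}
Let $p$ be any prime and let $N$ be prime to $p$. For $Q\in\TT[\Gamma]$ the following are equivalent.
\begin{enumerate}
\item $Q\in\cI$.
\item There is a class $\z_{\Kato,Q}\in H^1_{\Iw}(\Z[1/Np],E)$ which induces $Q\cdot\z_{\Kato}$ on the cuspidal cohomology of every weight $k\ge2$ and every level in the tower.
\item There is a class in $H^1_{\Iw}(\Q_p,E)$ which induces $Q\cdot\loc_p\z_{\Kato}$ in weight two.
\end{enumerate}
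When they hold, $\z_{\Kato,Q}$ is unique and
$$\z_{M,Q}=\loc_p(\z_{\Kato,Q})\quad\text{in }H^1_{\Iw}(\Q_p,E).$$
They hold for $Q_\ell=1-T_\ell\sigma_\ell^{-1}+\ell S_\ell\sigma_\ell^{-2}$, for every prime $\ell\nmid Np$.
\end{theorem}

They can fail for $Q=1$ (Remark \ref{r:11}), so the factor $Q$ cannot be omitted in general.

\begin{cor}\label{C}
\begin{enumerate}
\item Let $\fm$ be a maximal ideal of $\TT$ whose residual representation has no power of the cyclotomic character as a constituent. Then the idempotent of $\TT_\fm$ lies in $\cI$. Thus over $E_\fm$ both classes are integral and they agree, with no auxiliary factor.
\item Let $V$ be an absolutely irreducible representation attached to a $\overline\Q_p$-point of $\TT$, for instance a point of weight one or a non-classical point. Then $\z_M(V)$ is defined, and it is the localization of a global class, obtained by specializing the universal Kato class.
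\end{enumerate}
\end{cor}

Nakamura \cite{N} constructed Kato's class over $\TT_\fm$ for $p\ge5$ and absolutely irreducible residual representations satisfying local conditions at $p$. He left the question of integrality at Eisenstein ideals open. That question was studied for Hida families by Fukaya, Kato and Sharifi \cite{FKS}, and for elliptic curves by Wuthrich \cite{W}.

We compute dual exponentials of $\z_M$ only for supercuspidal forms of weight two, where the computation is that of \cite{Z} (see also \cite{C2,EPW}). These forms are dense, by an argument of Scholze \cite{S} (see also \cite{EP}). To pass to the limit we need a Kirillov model for all of completed cohomology. The idea of obtaining one by restricting classes to a disc around a cusp is due to Colmez and Wang, and we use a Kummer-theoretic version of their construction. We deduce its injectivity modulo $p$ from the unbounded denominators theorem of Calegari, Dimitrov and Tang \cite{CDT}. This is what allows us to work at every maximal ideal. Only the action of $P(\Q_p)$ enters the definition of $\z_M$, and we neither use nor prove that $\Phi_f$ extends to a $\GL_2(\Q_p)$-equivariant map.

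\vskip 0.5em
\noindent\textbf{Organization of the paper.} Section \ref{s:Kato} recalls Kato's results. Section \ref{s:Kir} constructs the Kirillov model. Section \ref{s:Phi} inverts it and defines $\z_M$. Section \ref{s:rec} proves the reciprocity law in the supercuspidal case, and Section \ref{s:wt} extends it to all forms. Section \ref{s:glob} shows that $\z_{M,Q}$ is global and completes the proofs.

\section{Notations and conventions}

Fix embeddings of $\overline\Q$ in $\C$ and in $C=\C_p$. We trivialize $\Z_p(1)$ by $\zeta_{p^n}=e^{2\pi i/p^n}$. Let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$, and let $G'$ be its closed commutator subgroup. Put $H=\Gal(\overline\Q_p/\Q_p(\zeta_{p^\infty}))$ and $\Lambda=\Z_p[[\Gamma]]$, and let $\sigma_a\in\Gamma$ correspond to $a\in\Z_p^*$. The letter $\chi$ denotes a character of finite order of $\Z_p^*$, and $L$ is a sufficiently large finite extension of $\Q_p$.

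For a compact Galois module $T$ we write
$$\bH(T)=H^1_{\Iw}(\Z[1/Np],T),\qquad \bH_p(T)=H^1_{\Iw}(\Q_p,T),$$
the limits being taken along $\Q(\zeta_{p^n})$. Both functors are left exact and commute with inverse limits. In particular they preserve $p$-torsion freeness. For a finite dimensional representation we apply them to a lattice and invert $p$.

\subsubsection*{Modular curves}
For $r\ge2$ let $Y_r$ be Kato's curve $Y(p^r,Np^r)$ over $\Q$, and let $X_r$ be its compactification. It classifies elliptic curves $\mathcal E$ with independent points $e_1,e_2$ of orders $p^r$ and $Np^r$. The map
$$\tau\mapsto\big(\C/(\Z+\Z N\tau),\,-1/p^r,\,\tau/p^r\big)$$
uniformizes a geometric component, with group $\Delta_r=\Gamma_1(N)\cap\Gamma(p^r)$. (Kato's variable is $-1/N\tau$.) We denote its compactification by $X_r^\circ$. With $q=e^{2\pi i\tau}$, the functions on $X_r$ are the modular functions for $\Delta_r$ with expansion in $\Q(\zeta_{p^r})((q^{1/p^r}))$.

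The group $\GL_2(\Q_p)$ acts on the tower over $\Q$. The elements $u(b)=\mat1b01$ and $d(a)=\mat a001$ generate $P=P(\Q_p)$. We normalize the action so that $u(b)$ is pullback by $\tau\mapsto\tau+b$ for $b\in\Z[1/p]$, and $d(p)$ is pullback by $\tau\mapsto\tau/p$. For $a\in\Z_p^*$, the element $d(a)$ is pullback by $e_1\mapsto ae_1$; it applies $\sigma_a$ to the coefficients of a function. Put $u=u(1)$. For $c$ prime to $Np$, let $d'(c)$ be pullback by $e_2\mapsto ce_2$.

The Hecke operators $T_m$ (for $p\nmid m$) and $S_m$ (for $m$ prime to $Np$) commute with $\GL_2(\Q_p)$. They are normalized so that $d(m)T_m$ and $d(m)^2S_m$ induce the classical Hecke and diamond operators on $X_r^\circ$. Thus $T_m$ is Kato's $T'(m)\mat{1/m}001^*$.

Let $W_{k,r}$ be the cuspidal direct summand of $H^1(Y_{r,\overline\Q},\Sym^{k-2}(T_p\mathcal E)(1))[1/p]$. There is a decomposition, compatible with the Betti and de Rham realizations,
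\begin{equation}\label{dec}
W_{k,r}\otimes\overline\Q_p=\bigoplus_g V_g^*\otimes\pi_p(g)^{K(p^r)}\otimes m_g .
\end{equation}
Here $g$ runs over the newforms of weight $k$ and tame level dividing $N$, and $m_g$ is the space of tame oldforms, on which the $T_m$ act. In Kato's notation $V_g^*=V(g^*)(k-1)$, where $g^*$ is the conjugate form.

\subsubsection*{The algebras $\TT$ and $E$}
Put
$$\cT_r=H^1(X_{r,\overline\Q},\Z_p(1)),\qquad \cT=\varinjlim\cT_r,\qquad\cV=\cT[1/p],\qquad\cH=\cV/\cT,$$
and $\cV_r=\cT_r[1/p]=W_{2,r}$. The completed cohomology $\widetilde H^1$ is the rational Tate module of $\cH$. Let $\TT\subset E$ be the closed subalgebras of $\prod_r\End(\cT_r)$ generated by the $T_m$, and by the $T_m$ and $G$, respectively.

Taking the trace on the first factor of \eqref{dec} gives a $\TT$-linear map $\tr:E\to\TT$, which sends an arithmetic Frobenius at $\ell$ to $T_\ell$. An element $e\in E$ vanishes if and only if $\tr(e\eta)=0$ for all $\eta\in G$. Hence, if $\lambda:\TT\to L$ is continuous and $\lambda\circ\tr$ is the character of an absolutely irreducible representation $V$ of $G$, then $V$ is an $E$-module.

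For $\eta\in G'$ put $h_\eta=\tr(\eta)-2\in\TT$. The letter $h$ always denotes an element of this form. At level $r$, it is a limit of operators $T_\ell-1-\ell$ with $\ell\equiv1\bmod Np^r$, and these kill the cusps. So $h$ maps $H^1(Y_{r,\overline\Q},\Z_p(1))$ into $\cT_r$, and it lifts to a map $\cT_r\to H^1_c(Y_{r,\overline\Q},\Z_p(1))$.

On an absolutely irreducible two-dimensional representation, in any characteristic, some $h$ is nonzero. Otherwise the normal subgroup $G'$ would act unipotently, hence trivially.

\subsubsection*{The modular symbol}
By the Manin--Drinfeld theorem, integration from $i\infty$ to $0$ on $X_r^\circ$ defines a linear form
$$\cM=\{0-\infty\}:\cV\to\Q_p .$$
It is fixed by $d(p)$, and $\cM\circ h$ is integral on $\cT$. By definition,
$$\cI=\{Q\in\TT[\Gamma]:\ \cM(Q^*(u-1)\cT)\subset\Z_p\}.$$

\begin{lemma}\label{l:Q}
The set $\cI$ contains every $h$ and every $Q_\ell$.
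\end{lemma}

\begin{proof}
The first assertion is clear. The form $\cM\circ Q_\ell^*$ is integration over the integral chain
$$\{\infty,0\}-\sum_{i=0}^{\ell-1}\{\infty,ip^r/\ell\}+(\ell-1)\langle\ell\rangle\{\infty,0\}$$
of $X_r^\circ$, where $\{x,y\}$ is the path from $x$ to $y$. For $i\ne0$ the cusp $ip^r/\ell$ equals $\langle\ell\rangle0$. So the boundary of the chain is supported on $\infty$ and $\langle\ell\rangle\infty$. These cusps are fixed by $u$, so $u-1$ takes the chain to an integral cycle.
\end{proof}

\begin{remark}\label{r:11}
Take $N=11$ and $p=5$. The cusps $0$ and $1/5$ of the elliptic curve $X_1(11)$ differ by a point of order $5$. Hence $\cM\circ(u-1)\circ d(5)=\cM\circ(u(1/5)-1)$ is not integral, and $1\notin\cI$. Compare \cite{W}.
\end{remark}

\section{Special values of $L$-functions in terms of Kato's classes}\label{s:Kato}

We write $\per$ for the period map and $\iota$ for complex conjugation on Betti cohomology. We put $x^\pm=\frac12(1\pm\iota)x$.

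\begin{theorem}[{Kato \cite[Theorems 12.4, 12.5 and 13.5]{K}}]\label{t:Kato}
Let $g$ be a newform of weight $k\ge2$. Let $Z(\chi)=L_{(p)}(g,\chi,1)$ be its twisted $L$-value, with the Euler factor at $p$ removed.
\begin{enumerate}
\item $\bH(V_g^*)$ is free of rank one over $\Lambda\otimes L$, and $Z(\chi)\ne0$ for all but finitely many $\chi$.
\item There is a linear map $\z=\z_{\Kato}(g):V_g^*\to\bH(V_g^*)$ with the following property. If $\gamma$ is a rational Betti class, then $\omega_n(\gamma)=\exp^*(\z(\gamma)_n)$ lies in the rational space of cusp forms tensored with $\Q(\zeta_{p^n})$. For $\chi$ modulo $p^n$ and $\pm=(-1)^k\chi(-1)$,
\begin{equation}\label{interp}
\sum_{a\in(\Z/p^n)^*}\chi(a)\per(\sigma_a\omega_n(\gamma))^\pm=(2\pi i)^{k-2}Z(\chi)\gamma^\pm .
\end{equation}
\end{enumerate}
\end{theorem}

The nonvanishing is due to Rohrlich and Jacquet--Shalika; for $k>2$ one also uses the functional equation. The theorem implies that an element of $\bH(V_g^*)$ is determined by its dual exponentials. In particular $\loc=\loc_p$ is injective on $\bH(V_g^*)$.

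We extend $\z$ to $W_{k,r}$. On $m_g$ we have
$$\sum_{p\nmid m}\chi(m)T_mm^{-s}=L_{(p)}(g,\chi,s)\sum_n t_n\chi(n)n^{-s},$$
where the last sum is finite and the $t_n$ are polynomials in the $T_\ell$ for $\ell\mid N$. On the $g$-part of \eqref{dec} put $\z=\z_{\Kato}=(\sum t_nn^{-1}\sigma_n^{-1})\,\z_{\Kato}(g)$. Then \eqref{interp} holds on $W_{k,r}$, with $Z(\chi)$ the value at $s=1$ of the operator-valued series above.

Let $E'$ be the $\Q_p$-algebra generated by $G$ and the $T_m$ in $\End(W_{k,r})$. Over $\overline\Q_p$ it contains each $\End(V_g^*)$. So $\z$ is induced by a unique class in $\bH(E')$.

Next we recall the Beilinson--Kato elements. Put
$$\sfM=\varprojlim\cT_r\ \subset\ \sfM'=\varprojlim H^1(Y_{r,\overline\Q},\Z_p(1)),$$
with respect to the trace maps. By Poincar\'e duality, a path between two cusps in the upper half plane defines an element of $\sfM'$. Let $\delta$ be the path from $i\infty$ to $0$. Cup product with $e_1^{k-2}$ modulo powers of $p$, followed by the trace, gives the moment map
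$$\mom_{k,r}:\sfM'\to H^1(Y_{r,\overline\Q},\Sym^{k-2}(T_p\mathcal E)(1)).$$
It commutes with $G$, $T_m$ and $d'(c)$, and it transforms $d(c)$ into $c^{2-k}d(c)$; see \cite[8.4 and 8.8]{K}. The class $\delta_{k,r}=\mom_{k,r}(\delta)$ is the class $\delta_{p^r,Np^r}(k,k-1)$ of \cite[4.7]{K}.

Fix an integer $c>1$ prime to $6Np$. Let $\beta_{k,n}$ be Kato's class ${}_{c,c}z^{(p)}_{p^n,Np^n}(k,1,k-1)$. By its definition \cite[8.4]{K}, the $\beta_{2,n}$ form a class in $H^1(G,\sfM')$, and $\beta_{k,n}$ is its image under $\mom_{k,n}$. By \cite[4.2, Theorems 4.6 and 9.5]{K}, $\exp^*\beta_{k,n}$ is a rational modular form on $Y_n$, and for $\pm=(-1)^k$
\begin{equation}\label{K46}
\per(\exp^*\beta_{k,n})^\pm=(2\pi i)^{k-2}Z(\mathbf 1)\,(c^2-c^{3-k}d(c))\,(c^2-c\,d'(c))\,\delta_{k,n}^\pm .
\end{equation}
Here $Z(\mathbf 1)$ is the value of $\sum_{p\nmid m}T_mm^{-s}$ at $s=1$.

For $n\ge r$ the constant field of $Y_n$ gives a map $Y_n\to Y_r\otimes\Q(\zeta_{p^n})$. Pushing $\beta_{k,n}$ forward and using Shapiro's lemma, we obtain an Iwasawa class $\bk_{k,r}$. The $\bk_{2,r}$ form a class $\bk\in\bH(\sfM')$, and $\mom_{k,r}(\bk)=\bk_{k,r}$. Put
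$$R_k=\big(c^2-c^{3-k}\sigma_c\,d(c)\big)\big(c^2-c\,\sigma_c\,d'(c)\big),$$
so that $\mom_{k,r}\circ R_2=R_k\circ\mom_{k,r}$. The next statement is a form of \cite[13.9--13.10]{K}; compare \cite[\S3]{N} and \cite{CW}.

\begin{prop}\label{p:BK}
After projection to $W_{k,r}$ we have $\bk_{k,r}=R_k\,\z(\delta_{k,r})$.
\end{prop}

\begin{proof}
The pushforward transforms $d(c)$, $d'(c)$ and $T_m$ into $\sigma_cd(c)$, $\sigma_cd'(c)$ and $\sigma_m^{-1}T_m$. The Betti cohomology of $Y_r\otimes\Q(\zeta_{p^n})$ is a sum of copies of that of $Y_r$, indexed by $a\in(\Z/p^n)^*$. The class $\delta_{k,n}$ maps to $\delta_{k,r}$ in the copy $a=1$.

Push \eqref{K46} forward and sum the copies with weights $\chi(a)$. This replaces $\sigma_a$ by $\chi(a)^{-1}$ and $\iota$ by $\chi(-1)\iota$. The result is the formula that \eqref{interp} gives for $R_k\z(\delta_{k,r})$. Each map $\per(\cdot)^\pm$ is injective on cusp forms. So the two classes have the same dual exponentials, and they are equal.
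\end{proof}

\section{The $p$-adic Kirillov model of completed cohomology}\label{s:Kir}

Consider series $\sum_{\nu>0}a_\nu q^\nu$ with coefficients in $C$ and exponents in $p^{-r}\Z$ for some $r$. Let $\cL$ be the $\Z_p$-module of those whose exponential has coefficients in $\cO_C$. Let $\cW\subset\cL$ consist of the series whose exponents are powers of $p$. We use two standard facts about Witt vectors.
\begin{itemize}
\item[(W1)] A series as above lies in $\cL$ if and only if $\sum_na_{mp^n}q^{p^n}\in\cW$ for every $m$ prime to $p$.
\item[(W2)] If $(y_n)_{n\ge0}$ is the ghost vector of an element of $W(\cO_C)$, then $\sum p^{-n}y_nq^{p^n}\in\cW$.
\end{itemize}

Let $K$ be a finite extension of $\Q_\ell(\zeta_{p^r})$, where $\ell$ is any prime. The Tate curve gives a morphism to $X_r^\circ$ from the spectrum of the principal ideal domain $\cO_K[[q^{1/p^r}]][1/\ell]$. Let $F$ be a function on $X_r^\circ$ over $K$, with $F(\infty)=1$ and divisor divisible by $p^n$. Then
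\begin{equation}\label{fact}
F=B^{p^n}U,\qquad U\in1+q^{1/p^r}\cO_K[[q^{1/p^r}]],
\end{equation}
with $B$ in the fraction field. The series $U$ is unique up to $p^n$-th powers of series of the same kind.

Take $\ell=p$ and $w\in\cT_r$. By Kummer theory, the restriction of $w$ modulo $p^n$ to $X_r^\circ$ is given by such a function $F_n$. The corresponding series $U_n$ are compatible modulo $p^n$-th powers, so they converge coefficientwise. Put
$$\kappa(w)=\log(\lim U_n)=\sum_\nu\kappa_\nu(w)q^\nu\in\cL,\qquad \sK(w)=\sum_{n\in\Z}\kappa_{p^n}(w)q^{p^n}\in\cW .$$
Extend these maps linearly to $\cV$. By the description of the Hodge--Tate map as a limit of logarithmic derivatives \cite{Cole}, $d\kappa(w)$ is the $q$-expansion of the image of $w$ in $H^0(X_{r,C},\Omega^1)$. Consequently
\begin{equation}\label{kap}
\begin{aligned}
\kappa_\nu(u(b)w)&=e^{2\pi ib\nu}\kappa_\nu(w),&\qquad \kappa_\nu(d(p)w)&=\kappa_{p\nu}(w),\\
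\kappa_\nu(d(a)\eta w)&=\eta(\kappa_\nu(w)),& \kappa_{p^n}(d(m)T_mw)&=m\,\kappa_{mp^n}(w),
\end{aligned}
\end{equation}
where $b\in\Z[1/p]$, $p\nmid m$, and $\eta\in G_{\Q_p}$ lifts $\sigma_a$.

\begin{theorem}[Calegari--Dimitrov--Tang \cite{CDT}]\label{t:CDT}
Let $\Psi$ be a modular form of integral weight for a subgroup of finite index in $\SL_2(\Z)$, holomorphic on the upper half plane and meromorphic at the cusps. If its coefficients at $\infty$ are integers of a number field, then $\Psi$ is modular for a congruence subgroup.
\end{theorem}

This is Theorem 1.0.1 of \emph{loc.\ cit.}, together with the remark on number fields that follows its proof.

\begin{prop}\label{p:qexp}
If $w\in\cV_r$ and $\sK(ew)\in\cW$ for all $e\in E$, then $w\in\cT_r$.
\end{prop}

\begin{proof}
By the second line of \eqref{kap} and (W1), we have $\kappa(d(a)ew)\in\cL$ for all $a\in\Z_p^*$ and $e\in E$. Suppose that $w\notin\cT_r$. After scaling, we obtain $w\in\cT_r\setminus p\cT_r$ such that
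\begin{equation}\label{hyp}
\kappa(d(a)\eta w)\in p\cL\qquad(a\in\Z_p^*,\ \eta\in G).
\end{equation}
The $d(a)$ permute the geometric components transitively. So we may assume that $w$ is nonzero modulo $p$ on $X_r^\circ$. Represent this restriction by a function $F$ over a number field, with $F(\infty)=1$ and divisor divisible by $p$. Then $F^{1/p}$ is meromorphic on the upper half plane. It transforms by a nontrivial character $\psi:\Delta_r\to\mu_p$ which is trivial on unipotent elements.

Choose a nonzero modular form $\Psi_0$ of level one with integer coefficients such that $\Psi=\Psi_0F^{1/p}$ is holomorphic. The congruence form $\Psi^p$ has bounded denominators, so we may assume that its coefficients are algebraic integers. We claim that the same is true of $\Psi$.

Let $v$ be a place above a prime $\ell$, and write $F=B^pU$ at $v$ as in \eqref{fact}. The series $U^{1/p}$ is $v$-integral. For $\ell\ne p$ this is automatic. For $\ell=p$ it follows from \eqref{hyp}: if $\eta\in G_\Q$ lifts $\sigma_a$, then applying $\eta$ to the coefficients of $F$ gives a function representing $d(a)\eta w$. Moreover $(\Psi_0B)^p=\Psi^p/U$ lies in the normal ring $\cO_K[[q^{1/p^r}]]$, and hence so does $\Psi_0B$. This proves the claim.

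By Theorem \ref{t:CDT}, $\psi$ extends continuously to the closure of $\Delta_r$ in $\SL_2(\widehat\Z)$. It kills the unipotent elements
$$\mat1{p^r}01,\qquad\mat10{Np^r}1,\qquad\mat10N1\mat1{p^r}01\mat10{-N}1 .$$
It therefore kills their $\widehat\Z$-powers, and so their components at each prime $\ell$.

For $\ell\ne p$ the first two topologically generate the closure of $\Gamma_1(N)$ in $\SL_2(\Z_\ell)$. At $p$ the three elements generate the Frattini quotient $\mathfrak{sl}_2(\mathbb F_p)$ of the principal congruence subgroup of level $p^r$; here we use $r\ge2$. Hence $\psi=1$, a contradiction.
\end{proof}

In particular $\cT\cap\cV_r=\cT_r$, and an element $w\in\cV$ is determined by the function $e\mapsto\sK(ew)$.

\section{The map $\Phi$ and the classes $\z_M$}\label{s:Phi}

Put $\tA=W(C^\flat)$ and $\tA^+=W(\cO_C^\flat)$. Let $\epsilon=(\zeta_{p^n})_n$, $\varpi=\epsilon-1$, $\mu=[\epsilon]-1$, $\xi=\mu/\varphi^{-1}(\mu)$ and $t=\log[\epsilon]$. Let $\theta:\B_{\dR}^+\to C$ be Fontaine's map. For a compact $G_{\Q_p}$-module $T$ and a finite dimensional representation $V$, put
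$$\sD(T)=\Hom_H(T,\tA[1/p]/\tA),\qquad\D(V)=\Hom_H(V,\tA[1/p])=\widetilde\D(V^*(1)).$$
In the first group, the maps are required to have open kernel. Define $\sD^+$ and $\D^+$ in the same way using $\tA^+$. The functor $\sD$ is exact, and $\sD(T)=\D(V)/\Hom_H(T,\tA)$ when $T$ is a lattice in $V$. We give $\D(V)$ the $p$-adic topology. The group $P$ acts by
$$u(b)x=[\epsilon^b]x,\qquad d(p)x=\varphi x,\qquad d(a)x=a\cdot\eta\circ x\circ\eta^{-1}\quad(\eta\text{ lifting }\sigma_a).$$

The Artin--Schreier sequence identifies $\sD(T)/(\varphi-1)$ with $H^1(H,T^\vee(1))$. So local duality identifies $\bH_p(T)$ with the $\varphi$-invariant homomorphisms $\sD(T)\to\Q_p/\Z_p$. Likewise it identifies $\bH_p(V)$ with the continuous $\varphi$-invariant linear forms on $\D(V)$. The pairing satisfies $\langle\sigma_ay,x\rangle=\langle y,d(a)^{-1}x\rangle$. Its sign is a convention, which we fix in \eqref{rec}.

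Let $\cA=\bigcup_r\varphi^r(\mu)^{-1}\tA^+$. Since $\mu$ is a unit of $\tA$, we have $\cA/p=C^\flat$ and $\cA[1/p]/\cA=\tA[1/p]/\tA$. For $y\in\cA[1/p]$ put
$$j(y)=\sum_{n\in\Z}\theta(t\varphi^n(y))\,q^{p^n}.$$
This map kills $\tA^+[1/p]$, and it transforms $\varphi$ into $q\mapsto q^{1/p}$. By \eqref{kap}, the relation
\begin{equation}\label{rel}
j(x(e))=\sK(ew)\quad\text{for all }e\in E
\end{equation}
between an $H$-equivariant map $x:E\to\cA[1/p]$ and a class $w\in\cV$ is preserved by $P$. It is also preserved by $E$, acting on $x$ by right translation.

\begin{lemma}\label{l:j}
We have $j(\cA)\subset\cW$. The induced map $j:\tA[1/p]/\tA\to\cW[1/p]/\cW$ has kernel $\tA^+[1/p]/\tA^+$.
\end{lemma}

\begin{proof}
For $y\in\tA^+$ we have $j(y/\mu)=\sum_{n\ge0}p^{-n}\theta(\varphi^ny)q^{p^n}$. The $\theta(\varphi^ny)$ are the ghost components of the image of $y$ under the natural map $\tA^+\to W(\cO_C)$. So (W2) gives the first assertion.

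For the second, it suffices to show that an element of $C^\flat$ of negative valuation has nonzero image in $\cW/p$. The valuation of $\varpi$ is $p/(p-1)$. After applying a power of $\varphi$, the element is therefore the reduction of $y/\mu$, where $y\in\tA^+$ and $\theta(y)\notin p\cO_C$. Then $\exp(j(y/\mu)/p)=1+p^{-1}\theta(y)q+\cdots$ is not integral.
\end{proof}

Let $\cV^{\scp}\subset\cV$ be the direct summand on which $\pi_p(g)$ is supercuspidal, and put $\cT^{\scp}=\cT\cap\cV^{\scp}$.

\begin{lemma}\label{l:dense}
$\cT^{\scp}$ is $p$-adically dense in $\cT$. Equivalently, $\cV^{\scp}\to\cH$ is surjective.
\end{lemma}

\begin{proof}
By \cite[Proposition 7.1]{S}, there are open subgroups $U_m\subset K(p^m)$ and surjections $\alpha_m:U_m\to\Z/p^m$ with the following property. An irreducible smooth representation containing $\psi\circ\alpha_m$, with $\psi\ne1$, is supercuspidal. Let $\mathcal R$ be the quotient of $\Z_p[\Z/p^m]$ by its norm element, viewed as a local system on the open curve of level $U_m$. It surjects onto the constant system $\Z/p^m$.

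Let $w\in\cT_r$ and $m\ge r$. The open curve has no $H^2$, so $w$ modulo $p^m$ lifts to a class with coefficients in $\mathcal R$. Pull this class back to a level where $\mathcal R$ is constant. Then apply a linear form $\mathcal R\to\Z_p$ lifting the map to $\Z/p^m$. We get a class $w'\equiv w\bmod p^m$ in the sum of the eigenspaces of the nontrivial $\psi\circ\alpha_m$.

The boundary cohomology has no supercuspidal constituent, so $w'\in\cT^{\scp}$. Finally $w-w'\in p^m\cT$, since $\cT$ is saturated in the cohomology of the open curves.
\end{proof}

Let $\cN_r\subset\cV_r\cap\cV^{\scp}$ consist of the vectors fixed by $P(\Z_p)$ and killed by $\sum_{i=0}^{p-1}u(i/p)$. In a supercuspidal representation, these conditions define the line spanned by the Kirillov function $\mathbf 1_{\Z_p^*}$. So $\cN_r\otimes\overline\Q_p$ is a finite sum of spaces $V_g^*\otimes m_g$, and the $\cN_r$ generate $\cV^{\scp}$ under $P$. Each of these $V_g^*$ is absolutely irreducible on $G_{\Q_p}$, because its Weil--Deligne representation is. The corresponding space $\cS_r$ of cusp forms consists of series $\sum_{p\nmid m}a_mq^m$ with rational coefficients.

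Let $\TT_r$ and $E_r$ be the images of $\TT$ and $E$ in $\End(\cN_r)$. By Lemma \ref{l:dense} and compactness, $E=\varprojlim E_r$. Hence $\sD(E)=\bigcup\sD(E_r)$.

\begin{prop}\label{p:Phi}
There is a unique map $\Phi:\sD(E)\to\cH$ such that $\sK(e\Phi(x))=j(x(e))$ in $\cW[1/p]/\cW$ for all $e\in E$. It is $E[P]$-linear and surjective, and its kernel is $\sD^+(E)$.
\end{prop}

\begin{proof}
For $w\in\cN_r$ we have $\sK(ew)=\kappa_1(ew)q$. By \eqref{kap} and Proposition \ref{p:qexp}, we get an injection
\begin{equation}\label{new}
\cN_r\to\Hom_{G_{\Q_p}}(E_r,C),\qquad w\mapsto(e\mapsto\kappa_1(ew)).
\end{equation}
Let $n$ be the rank of $\TT_r$. The duality between Hecke operators and cusp forms gives $\dim\cS_r=n$, so $\dim\cN_r=2n$. By \eqref{dec}, $E_r$ has rank $4n$, and half of its Hodge--Tate weights are zero. Thus \eqref{new} is bijective.

For a lattice $T$ in a representation $V$, the group $H^1(H,\Hom(T,\tA^+))$ is killed by $[\varpi]$ \cite[\S IV.2]{C0}. It follows that $\theta$ maps $[\varpi]\D^+(V)$ onto $\Hom_H(V,C)$. So for $w\in\cN_r$ we can choose $x_w\in\D(E_r[1/p])$, with values in $[\varpi]\xi^{-1}\tA^+[1/p]$, such that $\theta(tx_w(e))=\kappa_1(ew)$. It is unique modulo $\D^+$. Since $\theta(\varphi^n\xi)\ne0$ for $n\neq0$, the pair $(x_w,w)$ satisfies \eqref{rel}.

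Let $\cX_r$ be the span of $\D^+(E_r[1/p])$ and the $P$-translates of the $x_w$. For each $x\in\cX_r$ there is a unique $w(x)\in\cV^{\scp}$ satisfying \eqref{rel}. The map $x\mapsto w(x)$ is $E[P]$-linear. Every element of $\cV^{\scp}$ is of the form $w(x)$ for some $r$.

We claim that $\cX_r$ is dense in $\D(E_r[1/p])$. After extending scalars to $L$, the space $E_r[1/p]$ is a direct sum of absolutely irreducible two-dimensional $G_{\Q_p}$-representations $V_i$. Each $\D(V_i)/\D^+(V_i)$ is a topologically irreducible representation of $P$ \cite[\S\S III.3 and IV.5]{C1}. Each contains a nonzero $x_w$, because \eqref{new} is surjective. This proves the claim.

Thus every element of $\sD(E_r)$ is the image of some $x\in\cX_r$, and $w(x)$ modulo $\cT$ has the property required of its image under $\Phi$. Proposition \ref{p:qexp} shows that this property determines an element of $\cH$. So $\Phi$ is well defined and $E[P]$-linear. Lemma \ref{l:dense} gives surjectivity, and Lemma \ref{l:j} gives the kernel.
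\end{proof}

\begin{definition}\label{d:zM}
For $Q\in\cI$, let $\cM_Q:\cH\to\Q_p/\Z_p$ be induced by $\cM\circ Q^*\circ(u-1)$. Define $\z_{M,Q}\in\bH_p(E)$ by
$$\langle\z_{M,Q},x\rangle=\cM_Q(\Phi(x/\mu))\qquad(x\in\sD(E)).$$
\end{definition}

This functional is $\varphi$-invariant. Indeed $\varphi(x)/\mu=(1+u+\dots+u^{p-1})d(p)(x/\mu)$, we have $(u^p-1)d(p)=d(p)(u-1)$, and $\cM\circ Q^*$ is fixed by $d(p)$. For $Q=h$ the functional is simply $(\cM\circ h)\circ\Phi$.

Now let $V$ be an absolutely irreducible representation attached to $\lambda:\TT\to L$, and extend scalars to $L$. To $\gamma\in V$ and $x\in\D(V)$ we attach the map $e\mapsto x(e\gamma)$. Applying $\Phi$ on rational Tate modules gives a continuous $E[P]$-linear map
$$\Phi_V:V\otimes_L\big(\D(V)/\D^+(V)\big)\to\widetilde H^1\otimes L .$$
It is injective, by Proposition \ref{p:Phi} and the surjectivity of $E\otimes L\to\End(V)$.

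Choose $h$ with $\lambda(h)\ne0$. Since $h$ factors through cohomology with compact support, the $\lambda$-eigenspaces of $\widetilde H^1_c$ and $\widetilde H^1$ coincide. On them, the functional $\{0-\infty\}$ is $\lambda(h)^{-1}(\cM\circ h)$. We define $\z_M(V):V\to\bH_p(V)$ by
$$\langle\z_M(V)(\gamma),x\rangle=\{0-\infty\}(\Phi_V(\gamma\otimes x)).$$
By construction,
\begin{equation}\label{spec}
\z_{M,h}(\gamma)=\lambda(h)\,\z_M(V)(\gamma).
\end{equation}
For $V=V_f^*$, which is an $E$-module by Theorem \ref{t:wt} below, these are the maps $\Phi_f$ and $\z_M(f)$ of the introduction.

\section{An explicit reciprocity law, supercuspidal case}\label{s:rec}

The following lemma is close to the reciprocity law of \cite[Proposition VI.3.4]{C2}. We include a direct proof.

\begin{lemma}\label{l:exp}
Let $x\in\D(V)$ take values in $[\varpi]\xi^{-1}\tA^+[1/p]$, and let $\bar x\in\Hom_H(V,\B_{\dR}/\B^+_{\dR})$ be its polar part. The class of $x$ in $H^1(H,V^*)$ is the image of $\bar x$ under the connecting map of
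$$0\to\Q_p\to\B_{\crys}^{\varphi=1}\to\B_{\dR}/\B_{\dR}^+\to0 .$$
\end{lemma}

\begin{proof}
We may assume that $x$ maps a lattice $T$ into $[\varpi]\xi^{-1}\tA^+$. Choose a linear map $y:T\to\tA$ with $(1-\varphi^{-1})y=x$. The class of $x$ is the cocycle $\eta\mapsto(\eta-1)y$.

The map $y'=\mu y$ satisfies $y'-\xi\varphi^{-1}(y')=\mu x$. Comparing valuations shows that $y'$ is integral modulo $p$. By induction on powers of $p$, it takes values in $\tA^+$. Hence $y$ takes values in $\mu^{-1}\tA^+\subset\B_{\crys}$, and $y-x=\varphi^{-1}y$ takes values in $\B_{\dR}^+$.

The terms $t\varphi^n(x)=p^{-n}\varphi^n(tx)$ take values in $p^{-n}[\varpi]^{p^n}\mathbf A_{\crys}$. They tend to zero, and for $n\ge1$ they are killed by $\theta$. So $y''=\sum_{n\ge1}\varphi^n(x)$ converges, is $H$-equivariant, and takes values in $\B_{\crys}\cap\B_{\dR}^+$. Now $y+y''$ is fixed by $\varphi$, has polar part $\bar x$, and has the same coboundary as $y$.
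\end{proof}

Let $\z_r\in\bH(E_r)[1/p]$ be the class which induces $\z$ on $\cN_r$.

\begin{prop}\label{p:rec}
For all $x\in\cX_r$ we have $\langle\loc\z_r,x\rangle=\cM(w(x))$.
\end{prop}

\begin{proof}
Suppose first that $x\in\D^+$, so that $w(x)=0$. The reduction of $x$ to $W(\overline{\mathbb F}_p)[1/p]$ is invariant under $\Gal(\overline\Q_p/\Q_p^{\rm ab})$. It vanishes, since the $V_i$ are absolutely irreducible of dimension two. Hence $\sum_{n\ge0}\varphi^nx$ converges weakly and $x\in(1-\varphi)\D^+$. So the left side is zero too.

Both sides are $\varphi$-invariant, and $x_w$ is fixed by $P(\Z_p)$ modulo $\D^+$. It remains to treat $x=u(b)x_w$, where $b\in p^{-n}\Z$ with $n\ge1$, and $w\in\cN_r$ is a rational Betti class. The polar part of $x$ is the pullback of the linear form $t^{-1}e^{2\pi ib}\kappa_1$ on $\cN_r$ under $e\mapsto ew$. After a Tate twist, this form is invariant under the Galois group of $\Q_p(\zeta_{p^n})$.

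By Lemma \ref{l:exp}, the left side is the Tate pairing of $\z(w)_n$ with the Bloch--Kato exponential of this form. The map $\exp^*$ is adjoint to the exponential \cite[II, Theorem 1.4.1]{K0}, and $\kappa_1$ is the first Fourier coefficient $a_1$ of the Hodge--Tate map. Therefore
\begin{equation}\label{rec}
\langle\loc\z_r,x\rangle=\Tr_{\Q(\zeta_{p^n})/\Q}\big(e^{2\pi ib}a_1(\omega_n(w))\big)=\sum_{a\in(\Z/p^n)^*}e^{2\pi iab}\,a_1(\sigma_a\omega_n(w)),
\end{equation}
up to a sign which depends only on the conventions for local duality and for the comparison isomorphisms. We fix the sign of $\langle\ ,\ \rangle$ so that \eqref{rec} holds.

The last sum and $\cM(u(b)w)$ both extend $\C$-linearly in $w$. So it suffices to compare them for $w=\per(F)$ and $w=\iota\per(F)$, where $F=\sum a_mq^m\in\cS_r\otimes\C$.

In the first case, \eqref{interp} gives $\sum_a\chi(a)\sigma_a\omega_n(w)=Z(\chi)F$, whose first coefficient is $L(F,\chi,1)$. Expand the function $a\mapsto e^{2\pi iab}$ in characters of $(\Z/p^n)^*$, and recall that $a_m=0$ for $p\mid m$. The sum in \eqref{rec} becomes
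$$\sum_m a_me^{2\pi imb}m^{-s}\Big|_{s=1}=\int_{i\infty}^bF\,\frac{dq}q=\cM(u(b)w).$$
In the second case, \eqref{interp} acquires a factor $\chi(-1)$, which replaces $b$ by $-b$. The same happens to $\cM(u(b)w)$, because $\iota$ acts on $\cN_r$ through $\tau\mapsto-\bar\tau$.
\end{proof}

\begin{cor}\label{c:loc}
Let $Q\in\TT[\Gamma]$. Then $Q\in\cI$ if and only if $Q\loc\z_r\in\bH_p(E_r)$ for all $r$. In that case $Q\loc\z_r$ is the image of $\z_{M,Q}$.
\end{cor}

\begin{proof}
Put $\phi=\cM\circ Q^*\circ(u-1)$. Proposition \ref{p:rec} gives
$$\langle Q\loc\z_r,\mu x\rangle=\phi(w(x))\qquad(x\in\cX_r).$$
Suppose that $Q\in\cI$. The difference between $Q\loc\z_r$ and the image of $\z_{M,Q}$ is then a continuous linear form with values in $\Z_p$ on the dense $\Q_p$-subspace $\mu\cX_r$. So it is zero.

Conversely, suppose that every $Q\loc\z_r$ is integral. If $w=w(x)\in\cT^{\scp}$, the image of $x$ in $\sD(E_r)$ lies in $\ker\Phi=\sD^+$. So the image of $\mu x$ lies in $(1-\varphi)\sD(E_r)$, since $\sum_{n\ge0}\varphi^n(\mu x)$ converges weakly there. Thus $\phi$ is integral on $\cT^{\scp}$.

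By Lemma \ref{l:dense}, the restriction of $\phi$ to $\cT^{\scp}$ extends to an integral form $\phi'$ on $\cT$. For every $h$, the forms $\phi\circ h$ and $\phi'\circ h$ are integral and agree on $\cT^{\scp}$, so they are equal. Since $\cV=\sum_hh\cV$, we get $\phi=\phi'$. Hence $Q\in\cI$.
\end{proof}

\section{Images of $\z_{M,Q}$ in arbitrary weight}\label{s:wt}

The next identity is a version of the factorization of the Beilinson--Kato system in \cite{CW}.

\begin{prop}\label{p:fac}
For $Q\in\cI$ and every $h$, we have $Q\loc(h\bk)=R_2\,\z_{M,Q}(h\delta)$ in $\bH_p(\sfM)$.
\end{prop}

\begin{proof}
By Proposition \ref{p:BK} and Corollary \ref{c:loc}, the identity holds in the torsion-free supercuspidal quotient of each $\cT_r$. Poincar\'e duality identifies $\sfM$ with $\Hom(\cT,\Z_p)$. So by Lemma \ref{l:dense}, $\sfM$ embeds in the product of these quotients. We conclude by the left exactness of $\bH_p$.
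\end{proof}

Let $g$ be a newform of weight $k\ge2$ and tame level dividing $N$. By a \emph{$\chi$-projection} we mean a composite
$$\pr:\sfM'\xrightarrow{\ \mom_{k,r}\ }W_{k,r}\longrightarrow V_g^*\otimes m_g,$$
where the second map is given by a linear form on $\pi_p(g)^{K(p^r)}$ which transforms $d(a)$ into $\chi(a)$.

\begin{lemma}\label{l:span}
The vectors $\pr(\delta)$ span $V_g^*\otimes m_g$, even if finitely many $\chi$ are excluded.
\end{lemma}

\begin{proof}
We have $\iota\delta_{k,r}=\pm d(-1)\delta_{k,r}$, with a sign depending only on $k$. So $\pr(\delta)$ lies in an eigenspace of $\iota$ determined by $\chi(-1)$, and each eigenspace is a line tensored with $m_g$. It therefore suffices to prove the following. Given a nonzero linear form $v$ on $m_g$, for almost all $\chi$ and for $r$ large, $v$ does not kill the $\chi$-component of the $g$-part of $\delta_{k,r}$.

Under Poincar\'e duality, $v$ corresponds to a nonzero oldform $\sum_{n\mid N}\alpha_ng^*(n\tau)=\sum a_mq^m$. Choose the vector at $p$ with Kirillov function $\chi'\mathbf 1_{\Z_p^*}$, where $\chi'=\chi^{-1}$. This gives a cusp form on $Y_r$, for $r$ large, with expansion $F=\sum_{p\nmid m}\chi'(m)a_mq^m$ on $X_r^\circ$. Pairing with its period factors through $v$ and through the $\chi$-component.

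The section $e_1$ corresponds to the period $-1$ of $\C/(\Z+\Z N\tau)$. So the pairing with $\delta_{k,r}$ is a nonzero multiple of
$$\int_{i\infty}^0F\,\frac{dq}q=L_{(p)}(g^*,\chi',1)\sum_{n\mid N}\alpha_n\chi'(n)n^{-1}.$$
The first factor is nonzero for almost all $\chi$, by Theorem \ref{t:Kato}. The divisors of $N$ are distinct modulo the torsion of $\Z_p^*$, so $\sum\alpha_nn^{-1}\sigma_n$ is nonzero on every component of $\Lambda\otimes L$. Hence the second factor also has only finitely many zeros.
\end{proof}

\begin{theorem}\label{t:wt}
The actions of $G$ and the $T_m$ make $W_{k,r}$ a continuous $E$-module. For $Q\in\cI$, the class $\z_{M,Q}$ induces $Q\loc\z$ on $W_{k,r}$.
\end{theorem}

\begin{proof}
It suffices to treat $W=V_g^*\otimes m_g$. Choose $h=h_\eta$ such that $h(g)=\tr(\eta\,|\,V_g^*)-2$ is nonzero. The $\chi$-projections are continuous and commute with $G$ and the $T_m$. So $\pr(h\delta)=h(g)\pr(\delta)$. By Lemma \ref{l:span}, $W$ is a quotient of a finite sum of copies of $\sfM\otimes L$. This proves the first assertion, and shows that each $\pr$ is $E$-linear on $\sfM$.

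Apply $\pr$ to Proposition \ref{p:fac} and use Proposition \ref{p:BK}. With $\gamma=\pr(\delta)$ we obtain
\begin{equation}\label{tors}
\big(c^2-c^{3-k}\chi(c)\sigma_c\big)\big(c^2-c\,\varepsilon\chi(c)^{-1}\sigma_c\big)\big(\z_{M,Q}(\gamma)-Q\loc\z(\gamma)\big)=0 .
\end{equation}
Here $\varepsilon$ is the nonzero scalar by which the central element $d(c)d'(c)$ acts on the $g$-part.

The $\Lambda[1/p]$-module $\bH_p(W)$ is finitely generated, so $\sigma_c$ has only finitely many eigenvalues on it. The integer $c$ topologically generates an open subgroup of $\Z_p^*$, so $\chi\mapsto\chi(c)$ has finite fibres. Hence for almost all $\chi$ the first two factors in \eqref{tors} are injective. Lemma \ref{l:span} finishes the proof.
\end{proof}

\section{Comparison with Kato's Euler system}\label{s:glob}

It remains to show that $Q\z_r$ is integral as a global class. We call a maximal ideal $\fm$ of $\TT$ \emph{Eisenstein} if its residual representation is not absolutely irreducible. The next two lemmas treat the two kinds of maximal ideals.

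\begin{lemma}\label{l:FW}
Let $A$ be a finite $\Z_p[G]$-module, and let $y\in\bH(A)$ satisfy $\loc y=0$. Then $y=0$ in each of the following cases:
\begin{enumerate}
\item $y$ is fixed by an open subgroup of $\Gamma$;
\item $G$ acts on every simple subquotient of $A$ through an abelian group.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_\infty\subset G$ be the subgroup fixing $\Q(\zeta_{p^\infty})$, and let $\Gamma_n\subset\Gamma$ be the subgroup fixing $\zeta_{p^n}$.

(1) For $n$ large and all $i$, the restriction of $y_n$ to $G_\infty$ is $p^i$ times that of $y_{n+i}$. So it is zero. For $n$ large, $y_n$ therefore lies in $\Hom(\Gamma_n,A^{G_\infty})$. This group injects into $\Hom(\Gamma_n,A^H)\subset H^1(\Q_p(\zeta_{p^n}),A)$.

(2) By left exactness we may assume that $A$ is simple. Then $G$ acts through an abelian group of order prime to $p$. Let $F$ be the field cut out by $A$, and put $F_\infty=F(\zeta_{p^\infty})$. The class group of $\cO_{F_\infty}[1/Np]$ is $p$-divisible, by the Ferrero--Washington theorem \cite{FW}. Its Brauer group has no $p$-torsion. Hence $H^2(\cO_{F_\infty}[1/Np],\mu_p)=0$, and so $H^2(G_\infty,A^\vee(1))=0$.

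By Poitou--Tate duality, $\bH(A)$ injects into the sum of the local Iwasawa cohomology groups at the primes dividing $Np$. Those away from $p$ are finite. So $\ker(\loc)$ is finite, and (1) applies.
\end{proof}

\begin{lemma}\label{l:gen}
Let $\fm$ be non-Eisenstein, and choose $h\notin\fm$.
\begin{enumerate}
\item We have $E_\fm\cong M_2(\TT_\fm)$, and there is a continuous $E$-linear surjection $\sfM_\fm\to\TT_\fm^2$.
\item The images of the $\GL_2(\Q_p)$-translates of $h\delta$ span a dense submodule of $\sfM_\fm$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \cite{Car} there is a representation $G\to\GL_2(\TT_\fm)$ with trace $\tr$. The algebra $\TT_\fm[[G]]$ surjects onto both $E_\fm$ and $M_2(\TT_\fm)$. In both cases the kernel is the radical of the trace form. This gives the isomorphism.

For open ideals $\mathfrak a\subset\TT_\fm$, consider the groups $\Hom_{\TT[H]}(E_\fm,\tA\otimes\TT_\fm/\mathfrak a)$. The transition maps are surjective, since $E_\fm$ is free and $(\tA\otimes-)^H$ is exact. So we may choose a compatible system $x$ whose reduction modulo $\fm$ does not take values in $\tA^+\otimes\TT/\fm$. The map
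$$\TT_\fm^\vee\to\cH,\qquad\phi\mapsto\Phi((1\otimes\phi)\circ x)$$
is $\TT$-linear. By Proposition \ref{p:Phi} it is nonzero on the socle $(\TT/\fm)^\vee$, which is simple. So it is injective.

Twist Poincar\'e duality by the automorphism of the complex tower given adelically by $\alpha\mapsto\det(\alpha)^{-1}\alpha w_N$, where $w_N$ is the Atkin--Lehner element at $N$. This automorphism exchanges $T_m$ with its transpose. We obtain a $\TT$-linear isomorphism $\cH^\vee\cong\sfM$, and hence a $\TT$-linear surjection $\sfM_\fm\to\TT_\fm$.

By Morita equivalence, $\sfM_\fm=\TT_\fm^2\otimes_{\TT_\fm}\sfM_1$ for some $\sfM_1$. Since $\TT_\fm$ is local, $\sfM_1$ also surjects onto $\TT_\fm$. This proves (1).

(2) Let $\Delta\subset\SL_2(\Z[1/p])$ be the group of matrices congruent to $\mat1*01$ modulo $N$. By a theorem of Vaserstein \cite{V} (see also \cite{Li}), it is generated by its upper and lower unipotent matrices. It acts on the paths $\{x,y\}\in\sfM'$ through $\GL_2(\Q_p)$.

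The span of the translates of $\delta$ contains $\{\infty,\alpha\infty\}$ for each generator $\alpha$. Indeed this path is $0$ if $\alpha$ is upper triangular, and it is $\delta-\alpha\delta$ if $\alpha$ is lower triangular. By the cocycle relation, the span contains $\{\infty,\alpha\infty\}$ for all $\alpha\in\Delta$.

For $\alpha\in\Delta_r$ these paths generate $H_1(X_r^\circ,\Z_p)$, and the $d(a)$ give the other components. So the image of the span at level $r$ contains $\cT_r$. Now apply $h$, which is a unit of $\TT_\fm$.
\end{proof}

\begin{prop}\label{p:glob}
If $Q\in\cI$, then $Q\z_r\in\bH(E_r)$ for all $r$.
\end{prop}

\begin{proof}
We work at one maximal ideal $\fm$ at a time. Let $T$ be a direct summand of the left module $E_{r,\fm}$. For $\gamma\in T$, let $o(\gamma)$ be the image of $Q\z_r(\gamma)$ in
$$\bH(T)\otimes\Q_p/\Z_p\ \subset\ \varinjlim_n\bH(T/p^n).$$
The transition maps in this limit, and in its local analogue, are injective. By Corollary \ref{c:loc}, $\loc o(\gamma)=0$. We must show that $o=0$. If $\fm$ is Eisenstein, this follows from Lemma \ref{l:FW}(2).

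Suppose that $\fm$ is not Eisenstein, and choose $h\notin\fm$. It suffices to treat $Q=h$ and $T=\TT_{r,\fm}^2$. Lemma \ref{l:gen} gives an $E$-linear surjection $\pi:\sfM\to T$, and it shows that the vectors $\gamma=\pi(\alpha h\delta)$, for $\alpha\in\GL_2(\Q_p)$, span $T$ over $\Z_p$.

Apply $\pi\circ\alpha$ to Proposition \ref{p:fac}. The left side is the localization of an integral global class. By Corollary \ref{c:loc}, the right side is the localization of
$$c^4h\z_r(\gamma)+\sigma_c\,h\z_r(\gamma')+\sigma_c^2\,h\z_r(\gamma'')$$
for some $\gamma',\gamma''\in T$. Since $\loc$ is injective on $\bH(T)[1/p]$, we obtain
$$c^4o(\gamma)+\sigma_co(\gamma')+\sigma_c^2o(\gamma'')=0 .$$

So the finite group $O=o(T)$ satisfies $O\subset\sigma_cO+\sigma_c^2O$. Then $O+\sigma_c^{-1}O$ is a finite group stable under $\sigma_c^{-1}$. Its elements are fixed by a power of $\sigma_c$, hence by an open subgroup of $\Gamma$. Lemma \ref{l:FW}(1) gives $O=0$.
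\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $Q\in\cI$. By Proposition \ref{p:glob}, the classes $Q\z_r$ define an element $\z_{\Kato,Q}$ of $\varprojlim\bH(E_r)=\bH(E)$. By Corollary \ref{c:loc}, its localization is $\z_{M,Q}$. By Theorem \ref{t:wt} and the injectivity of $\loc$ on $\bH(W_{k,r})$, it induces $Q\z$ on every $W_{k,r}$. So (1) implies (2).

The module $E_r$ embeds in a finite sum of copies of $\cN_r$. So a global or local class with coefficients in $E_r$ is determined by the map it induces on $\cN_r$. This gives the uniqueness of $\z_{\Kato,Q}$. It also shows that a class as in (3) maps to $Q\loc\z_r$ for every $r$. Hence (3) implies (1), by Corollary \ref{c:loc}. Clearly (2) implies (3). The last assertion is Lemma \ref{l:Q}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $N$ to be the tame level of $f$. Then $m_f$ is a line, and $\z=\z_{\Kato}(f)$ on $V_f^*$. Choose $h$ which is nonzero on $V_f^*$. Apply Theorem \ref{t:wt} with $Q=h$, and use \eqref{spec}.
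\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
(1) By the equivalence in Theorem \ref{B}, it suffices to show that $\cI$ generates the unit ideal of $\TT_\fm[[\Gamma]]$. If $\fm$ is not Eisenstein, some $h$ is a unit.

Otherwise let $\psi_1,\psi_2$ be the residual characters, and let $\omega$ be the cyclotomic character modulo $p$. The maximal ideals of $\TT_\fm[[\Gamma]]$ correspond to the powers $\omega^i$. Modulo such an ideal, $Q_\ell$ is the value of $(1-\psi_1\omega^{-i})(1-\psi_2\omega^{-i})$ at a Frobenius at $\ell$. A group is not the union of two proper subgroups. So by Chebotarev's theorem, some $Q_\ell$ is nonzero modulo this ideal.

(2) Choose $h$ with $\lambda(h)\ne0$. By \eqref{spec} and Theorem \ref{B}, we have $\z_M(V)(\gamma)=\loc\big(\lambda(h)^{-1}\z_{\Kato,h}(\gamma)\big)$ for all $\gamma\in V$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CDT} F. Calegari, V. Dimitrov and Y. Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. \textbf{38} (2025); arXiv:2109.09040.

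\bibitem{Car} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. \textbf{165} (1994).

\bibitem{Cole} R. Coleman, \emph{Hodge--Tate periods and $p$-adic abelian integrals}, Invent. Math. \textbf{78} (1984).

\bibitem{C0} P. Colmez, \emph{Th\'eorie d'Iwasawa des repr\'esentations de de Rham d'un corps local}, Ann. of Math. \textbf{148} (1998).

\bibitem{C1} P. Colmez, \emph{$(\varphi,\Gamma)$-modules et repr\'esentations du mirabolique de $\GL_2(\Q_p)$}, Ast\'erisque \textbf{330} (2010).

\bibitem{C2} P. Colmez, \emph{Repr\'esentations de $\GL_2(\Q_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque \textbf{330} (2010).

\bibitem{CW} P. Colmez and S. Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, arXiv:2104.09200.

\bibitem{E} M. Emerton, \emph{$p$-adic $L$-functions and unitary completions of representations of $p$-adic reductive groups}, Duke Math. J. \textbf{130} (2005).

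\bibitem{EP} M. Emerton and V. Pa\v sk\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. \textbf{7} (2020).

\bibitem{EPW} M. Emerton, R. Pollack and T. Weston, \emph{Explicit reciprocity laws and Iwasawa theory for modular forms}, arXiv:2210.02013.

\bibitem{FW} B. Ferrero and L. Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. \textbf{109} (1979).

\bibitem{FKS} T. Fukaya, K. Kato and R. Sharifi, \emph{Modular symbols and the integrality of zeta elements}, Ann. Math. Qu\'ebec \textbf{40} (2016).

\bibitem{K0} K. Kato, \emph{Lectures on the approach to Iwasawa theory for Hasse--Weil $L$-functions via $B_{\dR}$, I}, Lecture Notes in Math. \textbf{1553} (1993).

\bibitem{K} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).

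\bibitem{Li} B. Liehl, \emph{On the group $\SL_2$ over orders of arithmetic type}, J. Reine Angew. Math. \textbf{323} (1981).

\bibitem{N} K. Nakamura, \emph{Zeta morphisms for rank two universal deformations}, Invent. Math. \textbf{234} (2023); arXiv:2006.13647.

\bibitem{S} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem{V} L. Vaserstein, \emph{On the group $\SL_2$ over Dedekind rings of arithmetic type}, Math. USSR Sb. \textbf{18} (1972).

\bibitem{W} C. Wuthrich, \emph{On the integrality of modular symbols and Kato's Euler system for elliptic curves}, Doc. Math. \textbf{19} (2014).

\bibitem{Z} Y. Zhou, \emph{Completed cohomology and Kato's Euler system for modular forms}, arXiv:1812.03272.

\end{thebibliography}

\end{document}
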